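# The exact uniqueness threshold for distributional solutions of the porous medium and fast diffusion equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Lebesgue spaces in which distributional solutions of $\partial_tu=\Delta(|u|^{m-1}u)$ are unique, for every $m>0$, $m\ne1$, and in every dimension. The threshold is an explicit exponent $p_m\in(\max\{1,m\},m+1)$ that does not depend on the dimension. Uniqueness holds in $L^{p_m}$, the endpoint included. Below $p_m$ it fails for every bounded integrable initial datum, and there are nonzero solutions with compact support in space and time. For $m>1$, the same exponent is the threshold for continuity of signed solutions.

## 1. Introduction

Fix $N\ge1$ and $m>0$, $m\neq1$. Put $m_*=\max\{1,m\}$ and consider
$$\partial_tu=\Delta\varphi(u),\qquad \varphi(u)=|u|^{m-1}u. \tag{1}$$
A *solution* in an open set $\mathcal O\subset\mathbb R^{1+N}$ is a function $u\in L^{m_*}_{\rm loc}(\mathcal O)$ satisfying (1) in distributions. A solution in $(0,T)\times\Omega$ has *initial datum* $u_0\in L^1_{\rm loc}(\Omega)$ if $u\in L^{m_*}_{\rm loc}([0,T)\times\Omega)$ and
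$$\iint \big(u\,\partial_t\psi+\varphi(u)\Delta\psi\big)+\int u_0\,\psi(0)=0\qquad\text{for all }\psi\in C_c^\infty([0,T)\times\Omega).$$
We ask how much integrability makes such a solution unique and regular.

### Previous results

The known answers require boundedness, a sign, extra regularity, or nearly finite energy.

* Brezis and Crandall [BC] proved uniqueness of bounded integrable solutions. Del Teso, Endal and Jakobsen [TEJ] extended this to nonlocal equations.
* The $H^{-1}$ method gives uniqueness in the finite-energy class, where $u\in L^{m+1}$; see [Br, V]. Marinoschi [M] used the Brezis–Ekeland principle to obtain existence and finite-energy uniqueness for very general time-dependent nonlinearities.
* Dahlberg and Kenig [DK] proved that for $m>1$ every *nonnegative* solution is Hölder continuous. Pierre [P] proved uniqueness for nonnegative integrable solutions with measure data that are bounded for positive times.
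* For $m<1$, Herrero and Pierre [HP] proved uniqueness without growth conditions, assuming $\partial_tu\in L^1_{\rm loc}$.
* For $N=1$, a primitive of $u$ solves the parabolic $(m+1)$-Laplace equation. For that equation Kinnunen and Lewis [KL] lowered the exponent needed for regularity from $m+1$ to $m+1-\delta$, for some small $\delta>0$.

To my knowledge, the range $m_*\le q<m+1$ was otherwise undecided for signed solutions in $L^q$. For the elliptic $p$-Laplace equation, Colombo and Tione [CT] constructed irregular very weak solutions, without identifying a sharp exponent.

### New results

Let $p=p_m$ be the root in $(m_*,m+1)$ of
$$\Big(\frac{p-1}{p-m}\Big)^{m-1}=\Big(\frac{p}{m+1-p}\Big)^{m+1}. \tag{2}$$
There is exactly one root, since on this interval the left side decreases from $+\infty$ and the right side increases to $+\infty$. For example,
$$p_2=\tfrac12\Big(3+\sqrt{6\sqrt3-9}\Big)\approx2.090,\qquad p_3=2+\tfrac2{\sqrt3},\qquad p_{1/m}=p_m/m.$$
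Write $S=(0,T)\times\mathbb R^N$, with $T<\infty$.

**Theorem 1 (the threshold).** *Let $u_0\in L^1\cap L^\infty(\mathbb R^N)$ and $q\ge m_*$.*

* *If $q\ge p_m$, there is exactly one solution in $L^1\cap L^q(S)$ with datum $u_0$.*
* *If $q<p_m$, there are infinitely many, even in $C([0,T];L^1\cap L^q(\mathbb R^N))$.*

Both statements follow from local theorems.

**Theorem 2 (rigidity).** *Let $u,\tilde u\in L^{p_m}_{\rm loc}(\mathcal O)$ be solutions.*

*(a) Kato's inequality $\partial_t|u-\tilde u|\le\Delta|\varphi(u)-\varphi(\tilde u)|$ holds in distributions.*

*(b) If $m>(N-2)_+/N$, in particular if $m>1$, then $u$ is locally Hölder continuous. The same holds for any $m$ if $u$ is locally bounded.*

*(c) Suppose $\mathcal O=S$ and that $u,\tilde u\in L^{p_m}_{\rm loc}([0,T]\times\mathbb R^N)$ have the same datum in $L^1_{\rm loc}$. If $m>1$, assume also that $\varphi(u)-\varphi(\tilde u)\in L^1(S)$. Then $u=\tilde u$.*

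**Theorem 3 (flexibility).** *Let $\bar u$ be a continuous solution in $\mathcal O$, let $\psi\in C_c^\infty(\mathcal O)$, and let $\varepsilon>0$. There is $\Phi\in C_c(\mathcal O)$ with $\|\Phi-\psi\|_\infty\le\varepsilon$ such that*
$$\Delta\Phi\in C(\mathbb R;L^q(\mathbb R^N))\quad\text{for all }1\le q<p_m,\qquad \varphi(\bar u+\Delta\Phi)=\varphi(\bar u)+\partial_t\Phi .$$
*In particular, $\bar u+\Delta\Phi$ is a solution.*

Taking $\bar u=0$ gives nonzero solutions with compact support in space and time. By Theorem 2(c), they do not belong to $L^{p_m}$. Thus the Dahlberg–Kenig theorem is false for signed solutions, and $p_m$ is exactly the exponent that restores it.

These examples also satisfy all the usual homogeneous boundary conditions. In particular, they are weak solutions with zero data in the sense of [M, Definition 1.1]. The finite-energy restriction used in the uniqueness proof of [M] therefore cannot simply be dropped.

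### Method

As in [P, DK], we work with a potential $U$ satisfying $\Delta U=u$ and $\partial_tU=\varphi(u)$. The main new tool is an integral maximum principle of Aleksandrov–Krylov type, Theorem 6, whose integrand has exactly the critical growth.

Its proof uses two obstacle problems and an average over scales. One of the obstacle problems is a partial balayage, a device recently used for weak-type estimates in [OSS]. The average is modelled on the representation of Burkholder's function by the Burkholder–Šverák integrand [BM]; see also [G].

Theorem 3 uses Faraco's staircase laminates [F, AFS]. Our staircase is a geometric version of the diagonal one in [CT], where the expression in (14) already appears. We realize it by oscillations that are equidistributed on every time slice, which gives continuity in time.

Throughout, $p=p_m$. By (2), the number
$$\lambda=\frac{(p-1)(m+1-p)}{p(p-m)}\qquad\text{satisfies}\qquad \lambda^m=\frac{p(p-1)}{(p-m)(m+1-p)}. \tag{3}$$

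## 2. A maximum principle with critical growth

### 2.1. The integrands

Define the positive constants
$$M=\frac1{m+1-p},\quad \alpha=\frac{m+1-p}{p-m},\quad \beta=\frac p{p-m},\quad K_1=\frac M{p-m},\quad K_2=\frac{mM\lambda^m}{p-1}.$$
Note that $\beta>1$ and $\alpha=\lambda p/(p-1)>\lambda$. Substituting (3) gives
$$M\alpha=\frac1{p-m},\qquad M\beta=\frac{\lambda^m}{p-1},\qquad C_0:=M\alpha\beta+\frac{\lambda^m}p=K_1(\beta-1)=K_2(\alpha-\lambda). \tag{4}$$
The last three expressions all equal $mM/(p-m)^2$.

For $(\xi,\eta)\in\mathbb R^2$, put
$$X=(\xi-\alpha)^+,\qquad Y=\lambda^{-1}\big((\eta-\beta)^+\big)^{1/m},$$
and
$$\begin{aligned}G(\xi,\eta)={}&M\min\{\xi^+,\alpha+1\}\,\min\{\eta^+,\beta+\lambda^m\}\\&+K_1X^{p-m}(X^m+\eta-1)^++K_2Y^{p-1}(\lambda Y+\xi-\lambda)^+ .\end{aligned}$$
The function $G$ is continuous, nonnegative and nondecreasing in each variable. It vanishes when $\xi,\eta\le0$. By Young's inequality,
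$$G(\xi,\eta)\le C\big(1+|\xi|^p+|\eta|^{p/m}\big). \tag{5}$$
Hence $(\xi,\eta)\mapsto\int G(\xi,\eta)$ is continuous on $L^p\times L^{p/m}$ over any set of finite measure.

For $a,b>0$, let
$$\ell_{a,b}(\xi,\eta)=b\xi+a\eta-ab+(a-\xi)^+(b-\eta)^+ .$$
This equals $\xi\eta$ if $\xi\le a$ and $\eta\le b$, and equals $\xi\eta-(a-\xi)(b-\eta)$ otherwise. Finally, set
$$F(\xi,\eta)=\int_1^\infty \ell_{\alpha+s,\ \beta+(\lambda s)^m}(\xi,\eta)\,s^{p-m-2}\,ds. \tag{6}$$
The weight in (6) has total mass $M$.

**Lemma 4.**

*(i) If $\max\{\xi,\eta\}\ge0$, then $F(\xi,\eta)\le G(\xi,\eta)$.*

*(ii) If $u\in\mathbb R$ and $|v|\le\min\{1,\lambda\}$, then $G\big(u-v,\varphi(v)-\varphi(u)\big)=0$.*

*Proof.* (i) Put $x=\xi-\alpha$, $y=\eta-\beta$ and $\sigma=\max\{1,X,Y\}$. Then
$$F=M\xi\eta-\int_1^\sigma(s-x)(\lambda^ms^m-y)s^{p-m-2}\,ds=M\xi\eta+I(1)-I(\sigma),$$
where
$$I(s)=\frac{\lambda^ms^p}{p}-\frac{\lambda^mxs^{p-1}}{p-1}-\frac{ys^{p-m}}{p-m}-Mxys^{p-m-1}.$$
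By (4), $M\xi\eta+I(1)=C_0$. We distinguish three cases.

If $\sigma=1$, then $F=M\xi\eta$, with $\xi\le\alpha+1$ and $\eta\le\beta+\lambda^m$. Since $\xi$ and $\eta$ are not both negative, $F\le M\xi^+\eta^+\le G$.

If $\sigma=X$, then $x=X\ge1$, and (3) gives
$$-I(X)=\frac{\lambda^mX^p}{p(p-1)}+K_1yX^{p-m}=K_1X^{p-m}(X^m+y).$$
Using $C_0=K_1(\beta-1)$, we obtain
$$F=K_1X^{p-m}(X^m+\eta-1)-C_0(X^{p-m}-1)\le G.$$

If $\sigma=Y$, then $Y\ge1$ and $y=(\lambda Y)^m$, and (3) gives
$$-I(Y)=\lambda^mY^{p-1}\Big(\frac{mY}{p(p-m)}+\frac{mMx}{p-1}\Big)=K_2Y^{p-1}(\lambda Y+x).$$
Using $C_0=K_2(\alpha-\lambda)$, we obtain
$$F=K_2Y^{p-1}(\lambda Y+\xi-\lambda)-C_0(Y^{p-1}-1)\le G.$$

(ii) Let $\xi=u-v$ and $\eta=\varphi(v)-\varphi(u)$. Since $\xi\eta\le0$, the first term of $G$ vanishes.

If $X>0$, then $X=u-v-\alpha\le u$. Hence $X^m+\eta-1\le\varphi(v)-1\le0$.

If $Y>0$, then $(\lambda Y)^m=\varphi(v)-\varphi(u)-\beta\le\varphi(-u)$. Hence $\lambda Y\le-u$, and $\lambda Y+\xi-\lambda\le-v-\lambda\le0$. ∎

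### 2.2. The inequality on a lattice

Working first on a lattice avoids all regularity questions for the obstacle problems. Let $B\subset\mathbb R^N$ be a ball, $0<h\le1$, $\tau>0$ and $t^*=n\tau$. Set
$$\mathcal Q=\{\tau,2\tau,\dots,t^*\}\times(B\cap h\mathbb Z^N).$$
A *grid function* is a function on $\{0,\tau,\dots,t^*\}\times h\mathbb Z^N$ that vanishes outside $\mathcal Q$. For such a function $e$, define on $\mathcal Q$
$$\xi_e=-\Delta_he,\qquad \eta_e(t,x)=\frac{e(t,x)-e(t-\tau,x)}\tau ,$$
where $\Delta_h$ is the nearest-neighbour Laplacian. We write $\sum$ for summation over $\mathcal Q$ with weight $\tau h^N$. Spatial norms carry the weight $h^N$.

Lowering $e$ at one point can only increase $\xi_e$ and $\eta_e$ at the other points. In particular,
$$e\le e'\ \text{ and }\ e(P)=e'(P)\quad\Longrightarrow\quad \xi_e(P)\ge\xi_{e'}(P),\quad \eta_e(P)\ge\eta_{e'}(P). \tag{7}$$
Put $\omega(s)=\min\{s,s^2\}$.

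**Lemma 5.** *There is $C=C(m,B)$ such that every grid function $e\ge0$ satisfies*
$$\omega\big(\|e(t^*)\|_1\big)\le C\sum G(\xi_e,\eta_e).$$

*Proof. Step 1: an envelope from above.* Among grid functions $f\ge e$ with $\max\{\xi_f,\eta_f\}\ge0$ on $\mathcal Q$, choose $\hat e$ minimizing $\sum f$. A minimizer exists because the class is closed, is bounded below, and contains large multiples of $1_{\mathcal Q}$. Write $\hat\xi=\xi_{\hat e}$ and $\hat\eta=\eta_{\hat e}$.

Where $\hat e>e$, we have $\max\{\hat\xi,\hat\eta\}=0$, since otherwise $\hat e$ could be lowered at that point. So $G(\hat\xi,\hat\eta)=0$ there. Where $\hat e=e$, (7) gives $\hat\xi\le\xi_e$ and $\hat\eta\le\eta_e$. By Lemma 4(i),
$$F(\hat\xi,\hat\eta)\le G(\hat\xi,\hat\eta)\le G(\xi_e,\eta_e)\quad\text{on }\mathcal Q. \tag{8}$$

*Step 2: an envelope from below.* Fix $a\ge1$ and $b>0$. Among grid functions $0\le f\le\hat e$ with $\xi_f\le a$, choose $\tilde e$ maximizing $\sum f$. This class is compact and contains $0$. Write $\tilde\xi=\xi_{\tilde e}$ and $\tilde\eta=\eta_{\tilde e}$.

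Where $\tilde e<\hat e$, we have $\tilde\xi=a$, since otherwise $\tilde e$ could be raised at that point. Where $\tilde e=\hat e$, (7) gives $0\le a-\tilde\xi\le a-\hat\xi$ and $b-\tilde\eta\le b-\hat\eta$. In both cases,
$$(a-\hat\xi)^+(b-\hat\eta)^+\ge(a-\tilde\xi)(b-\tilde\eta).$$
With $g=\hat e-\tilde e\ge0$, this reads
$$\ell_{a,b}(\hat\xi,\hat\eta)\ge b\,\xi_g+a\,\eta_g+\tilde\xi\tilde\eta .$$

We sum the three terms on the right. First, $\sum\xi_g\ge0$, because interior edges cancel and edges leaving $B$ contribute nonnegative terms. Second, $\sum\eta_g=\|g(t^*)\|_1$. Third, summation by parts gives
$$\sum\tilde\xi\tilde\eta=\sum_{k=1}^n\big\langle\nabla_h\tilde e(k\tau),\,\nabla_h\tilde e(k\tau)-\nabla_h\tilde e((k-1)\tau)\big\rangle\ge\tfrac12\|\nabla_h\tilde e(t^*)\|_2^2 .$$
By the discrete Poincaré inequality, the last quantity is at least $c_B\|\tilde e(t^*)\|_1^2$. Since $e\le g+\tilde e$, we conclude that
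$$\sum\ell_{a,b}(\hat\xi,\hat\eta)\ge\|g(t^*)\|_1+c_B\|\tilde e(t^*)\|_1^2\ge c_B'\,\omega\big(\|e(t^*)\|_1\big).$$

*Step 3: averaging.* The function $\hat e$ does not depend on $a$ or $b$. Integrate the last inequality as in (6), and apply (8). ∎

### 2.3. The continuum inequality

**Theorem 6.** *Let $Q=(0,T)\times B$, and let $E\in C(\overline Q)$ be nonpositive on the parabolic boundary. Suppose that*
$$-\Delta E\le\xi,\qquad \partial_tE\le\eta\qquad\text{in }\mathcal D'(Q),$$
*with $\xi\in L^p(Q)$ and $\eta\in L^{p/m}(Q)$. Then*
$$\sup_{0<t<T}\omega\big(\|E^+(t)\|_{L^1(B)}\big)\le C(m,B)\int_QG(\xi,\eta).$$

*Proof.* Fix $t^*\in(0,T)$ and $\delta>0$. The set $K=\{E\ge\delta/2,\ t\le t^*\}$ is a compact subset of $Q$. Choose $\chi\in C_c(Q;[0,1])$ with $\chi=1$ on $K$.

Extend $E$ continuously, extend $\xi,\eta$ by zero, and mollify at scale $\varepsilon$. For small $\varepsilon$ we have $|E_\varepsilon-E|<\delta/2$ on $\overline Q$. We also have $-\Delta E_\varepsilon\le\xi_\varepsilon$ and $\partial_tE_\varepsilon\le\eta_\varepsilon$ on $\operatorname{supp}\chi$.

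Apply Lemma 5, on a fine grid, to $e=(E_\varepsilon-\delta)^+1_{\mathcal Q}$. Where $e=0$, we have $\xi_e,\eta_e\le0$, so $G(\xi_e,\eta_e)=0$. A point where $e>0$ lies in $K$. At such a point $e=E_\varepsilon-\delta$, while $e\ge E_\varepsilon-\delta$ at its spatial neighbours and its predecessor in time. Hence $\xi_e$ and $\eta_e$ are at most the corresponding difference quotients of $E_\varepsilon$.

Letting $h\to0$ and $\tau=t^*/n\to0$, we obtain
$$\omega\big(\|(E_\varepsilon(t^*)-\delta)^+\|_{L^1(B)}\big)\le C\int_Q\chi\,G(-\Delta E_\varepsilon,\partial_tE_\varepsilon)\le C\int_Q G(\xi_\varepsilon,\eta_\varepsilon).$$
Now let $\varepsilon\to0$, using (5), and then let $\delta\to0$. ∎

## 3. Proof of Theorem 2

We show that every $L^p$ solution is locally a strong limit of bounded solutions.

Let $B=B_r(0)$, $Q=(0,T)\times B$ and $\Sigma=(0,T)\times\partial B$. Let $\Delta_B^{-1}$ be the inverse of the Dirichlet Laplacian. Put $\zeta=(r^2-|x|^2)/(2N)$, so that $-\Delta\zeta=1$ in $B$ and $-\partial_\nu\zeta=r/N$ on $\partial B$. For data $\gamma=(f,g)\in L^1(B)\times L^1(\Sigma)$, set
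$$\|\gamma\|=\int_B\zeta|f|+\frac rN\int_\Sigma|g|.$$
We call the data *smooth* if $f\in C_c^\infty(B)$ and $g\in C_c^\infty(\Sigma)$. Let $T_l$ denote truncation at the levels $\pm l$.

### 3.1. Bounded solutions

The following facts are classical. We recall their proof.

**Lemma 7.** *Given a countable family of smooth data $\gamma=(f,g)$, one can associate to each member a bounded solution $v$ in $Q$ with the following properties. Primes refer to a second member of the family.*

*(i) There is $V\in C(\overline Q)$ with $\Delta V=v$, $\partial_tV=\varphi(v)$, $V(0)=\Delta_B^{-1}f$, and $V=\int_0^tg\,ds$ on $\Sigma$.*

*(ii) Both $\operatorname{ess\,sup}_t\int_B\zeta\,(v-v')^+$ and $\int_Q(\varphi(v)-\varphi(v'))^+$ are at most $\|(\gamma-\gamma')^+\|$.*

*(iii) For $0\le\psi\in C_c^\infty([0,T)\times B)$,*
$$\int_Q\big(|v-v'|\,\partial_t\psi+|\varphi(v)-\varphi(v')|\,\Delta\psi\big)+\int_B|f-f'|\,\psi(0)\ge0 .$$

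*(iv) For $0\le\psi\in C_c^\infty(Q)$ and $l>0$,*
$$\int_Q\psi\,|\nabla T_l\varphi(v)|^2\le l\int_Q\big(|v||\partial_t\psi|+|\varphi(v)||\Delta\psi|\big).$$

*Proof.* Replace $\varphi$ by the smooth increasing diffeomorphism $\varphi_\delta(s)=(s^2+\delta^2)^{(m-1)/2}s$. The problem
$$\partial_tv=\Delta w,\qquad w=\varphi_\delta(v),\qquad v(0)=f,\qquad w|_\Sigma=g$$
has a classical solution [LSU, Chapter V]. By the maximum principle it is bounded uniformly in $\delta\in(0,1)$.

The function $V=\Delta_B^{-1}f+\int_0^tw\,ds$ satisfies (i). It is Lipschitz on $\overline Q$ uniformly in $\delta$, because $\Delta V$ and $\partial_tV$ are bounded and its boundary values are fixed and smooth.

For smooth convex $j$ we have
$$j'(w-w')\,\partial_t(v-v')\le\Delta j(w-w').$$
Testing with $\zeta$ and letting $j(s)\to s^+$ gives (ii). Testing with $\psi$ and letting $j(s)\to|s|$ gives (iii). Testing the equation with $\psi T_lw$ gives (iv).

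It remains to let $\delta\to0$. By (iv) with large $l$, $\nabla w$ is bounded in $L^2_{\rm loc}(Q)$. The maps $\varphi_\delta^{-1}$ are equicontinuous on bounded sets. Hence spatial mollifications approximate $v$ in $L^1_{\rm loc}(Q)$ uniformly in $\delta$. By the equation, the mollifications at a fixed scale are locally Lipschitz in $(t,x)$, uniformly in $\delta$. The solutions are therefore precompact in $L^1(Q)$. Along a diagonal subsequence, (i)–(iv) pass to the limit for the whole family. ∎

### 3.2. Approximation of $L^p$ solutions

**Proposition 8.** *Let $B'$ be a ball centred at $0$, and let $u\in L^p((0,T)\times B')$ be a solution with datum $u_0\in L^1(B')$. For almost every concentric ball $B\Subset B'$, the data $\gamma=(u_0,\varphi(u)|_\Sigma)$ are integrable and have the following property. If smooth data $\gamma_k=(f_k,g_k)$ converge to $\gamma$ in $L^1$, then the solutions $v_k$ of Lemma 7 satisfy*
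$$v_k\to u\ \text{ in }L^\infty(0,T;L^1(\zeta\,dx)),\qquad\varphi(v_k)\to\varphi(u)\ \text{ in }L^1(Q).$$

*Proof. Step 1: smoothing.* Fix a concentric ball $B''\Subset B'$, and let $\kappa_n$ be spatial mollifiers. In $B''$, for almost every $t$,
$$\kappa_n*u(t)=\kappa_n*u_0+\int_0^t\Delta(\kappa_n*\varphi(u))\,ds .$$
Choose a smooth function $w_n$ within distance $1/n$ of $\kappa_n*\varphi(u)$ in $L^{p/m}(0,T;C^2(\overline{B''}))$. Set $u_n=\kappa_n*u_0+\int_0^t\Delta w_n\,ds$. Then, over $B''$,
$$\partial_tu_n=\Delta w_n,\quad u_n\to u\text{ in }L^p,\quad w_n\to\varphi(u)\text{ in }L^{p/m},\quad u_n(0)\to u_0\text{ in }L^1. \tag{9}$$
After passing to a subsequence, Fubini's theorem gives $w_n\to\varphi(u)$ in $L^1(\Sigma)$ for almost every concentric ball $B\subset B''$. Fix such a ball and put
$$U_n=\Delta_B^{-1}u_n(0)+\int_0^tw_n\,ds.$$
Then $\Delta U_n=u_n$ and $\partial_tU_n=w_n$.

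*Step 2: correcting the boundary values.* Fix $k$, and let $V_k$ be the potential of $v_k$ from Lemma 7(i). Let $H_n\in C(\overline B)$ be the time-independent solution of
$$-\Delta H_n=|f_k-u_n(0)|\ \text{ in }B,\qquad H_n=\int_0^T|g_k-w_n|\,dt\ \text{ on }\partial B .$$
Then $H_n\ge0$, and $|V_k-U_n|\le H_n$ on the parabolic boundary of $Q$. Green's formula gives
$$\int_BH_n=\big\|\gamma_k-(u_n(0),w_n|_\Sigma)\big\|\longrightarrow\|\gamma_k-\gamma\|. \tag{10}$$

*Step 3: comparison.* The function $E_n=V_k-U_n-H_n$ is continuous on $\overline Q$ and nonpositive on the parabolic boundary. Since $H_n$ is superharmonic and independent of time,
$$-\Delta E_n\le u_n-v_k,\qquad\partial_tE_n=\varphi(v_k)-w_n .$$
Choose $R>0$ with $|v_k|\le R\min\{1,\lambda\}$. Theorem 6, applied to $R^{-1}E_n(R^{1-m}t,x)$, gives
$$\sup_t\omega\big(R^{-1}\|E_n^+(t)\|_{L^1}\big)\le CR^{m-1}\int_QG\Big(\frac{u_n-v_k}R,\frac{\varphi(v_k)-w_n}{R^m}\Big).$$
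By (5) and (9), the integral converges as $n\to\infty$ to
$$\int_QG\Big(\frac uR-\frac{v_k}R,\ \varphi\Big(\frac{v_k}R\Big)-\varphi\Big(\frac uR\Big)\Big).$$
This is zero by Lemma 4(ii). Thus $(V_k-U_n-H_n)^+\to0$ in $L^1(Q)$. Since $\varphi$ is odd, the same argument applies to $U_n-V_k-H_n$. With (10), we obtain
$$\limsup_{n\to\infty}\|V_k-U_n\|_{L^1(Q)}\le T\|\gamma_k-\gamma\| .$$

*Step 4: conclusion.* Since $\Delta(V_k-U_n)=v_k-u_n$, every $\psi\in C_c^\infty(Q)$ satisfies
$$\Big|\int_Q(v_k-u)\psi\Big|\le T\|\gamma_k-\gamma\|\,\|\Delta\psi\|_\infty .$$
So $v_k\to u$ in distributions. By Lemma 7(ii), $v_k$ and $\varphi(v_k)$ are Cauchy sequences in the stated spaces. Their limits must therefore be $u$ and $\varphi(u)$. ∎

### 3.3. Completion of the proof

A local solution has initial datum $u(t_0)$ at every Lebesgue time $t_0$ of the map $t\mapsto u(t)\in L^1(B')$. After a translation, Proposition 8 thus applies near every point of $\mathcal O$.

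**Proof of (a).** Choose a ball that is admissible in Proposition 8 for both $u$ and $\tilde u$. Include both approximating sequences of data in one countable family. Lemma 7(iii) passes to the limit, including its initial term. A partition of unity gives (a).

**Proof of (b).** We use three known results.

1. If $m>1$, every nonnegative solution is locally Hölder continuous [DK].
2. Let $(N-2)_+/N<m<1$. Nonnegative bounded solutions with $\nabla\varphi(v)\in L^2_{\rm loc}$ obey interior $L^\infty$ bounds that depend on the solution only through its local $L^\infty_tL^1_x$ norm [HP; DGV, Appendix B].
3. For every $m>0$, a locally bounded solution with $\nabla\varphi(u)\in L^2_{\rm loc}$ is locally Hölder continuous, whether or not it changes sign [DGV, L].

Add to the family in Lemma 7 the zero data, the data $-\gamma_k$, and nonnegative smooth data $\gamma_k^*\to|\gamma|$. By Lemma 7(ii), the corresponding solutions $v_k^*$ are nonnegative and converge, in the sense of Proposition 8, to a solution $v^*$. Since $\|(\pm\gamma_k-\gamma_k^*)^+\|\to0$, the same estimate gives $|u|\le v^*$.

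If $m>(N-2)_+/N$, then $v^*$ is locally bounded, by result 1 applied to $v^*$ or result 2 applied to $v_k^*$. So $u$ is locally bounded under either hypothesis of (b).

Lemma 7(iv) passes to the limit and gives $\nabla T_l\varphi(u)\in L^2_{\rm loc}$ for every $l$. Hence $\nabla\varphi(u)\in L^2_{\rm loc}$, and result 3 applies.

**Proof of (c).** Put $D=|u-\tilde u|$ and $W=|\varphi(u)-\varphi(\tilde u)|$. The proof of (a), started at time $0$ on arbitrarily large balls, shows that for almost every $t$,
$$\int\chi D(t)\le\int_0^t\!\!\int W\Delta\chi\qquad\text{for all }0\le\chi\in C_c^\infty(\mathbb R^N). \tag{11}$$
Take $\chi=\chi_1(x/R)^k$, where $\chi_1\in C_c^\infty(B_2;[0,1])$ equals $1$ on $B_1$ and $k$ is a large integer. If $W\in L^1(S)$, letting $R\to\infty$ gives $D=0$.

For $m<1$ we follow [HP]. We have $W\le2D^m$. For $k\ge2/(1-m)$, we also have $|\Delta\chi|\le CR^{-2}\chi^m$. By (11) and Hölder's inequality, the finite number $y=\operatorname{ess\,sup}_t\int\chi D(t)$ satisfies
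$$y\le CTR^{N(1-m)-2}y^m .$$
So the average of $D(t)$ over $B_R$ is $O(R^{-2/(1-m)})$, uniformly in $t$. By Jensen's inequality, the averages of $Z=\int_0^tW\,ds$ over $B_R$ tend to zero. But $Z$ is nonnegative, and it is subharmonic by (11). Hence $Z=0$, and $u=\tilde u$. ∎

## 4. Proof of Theorem 3

Write $\mathcal D\phi=(\Delta\phi,\partial_t\phi)$. Adding $\mathcal D\phi$ to a pair $(u,w)$ preserves the linear equation $\partial_tu=\Delta w$. We use such perturbations to move the pair onto the graph
$$\Gamma=\{(a,\varphi(a)):a\in\mathbb R\}.$$
Every point of $\mathbb R^2$ has the form $z=(a,\varphi(b))$. For $q>m_*$, define
$$\rho(z)=|a|+|b|,\qquad d(z)=|a-b|,\qquad\Theta_q(z)=d(z)\rho(z)^{q-1}.$$
These functions are continuous, $d$ vanishes exactly on $\Gamma$, and
$$d^q\le\Theta_q\le\rho^q,\qquad \rho(z\pm z')\le C(\rho(z)+\rho(z')). \tag{12}$$

### 4.1. The staircase

A *splitting* replaces an atom of a measure by two atoms on the same horizontal or vertical line, preserving mass and barycentre. A *laminate with barycentre $z$* is a probability measure obtained from $\delta_z$ by finitely many splittings.

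**Lemma 9.** *Let $m_*<q\le q'<p$. There is $C(q,q')\ge1$ such that, for every $z\in\mathbb R^2$ and $\varepsilon>0$, some laminate $\nu$ with barycentre $z$ satisfies*
$$\int\rho(y-z)^q\,d\nu(y)\le C(q,q')\,\Theta_q(z),\qquad\int\Theta_{q'}\,d\nu\le\varepsilon. \tag{13}$$
*For fixed $\varepsilon$ and $z$ in a bounded set, the supports can be kept in a bounded set.*

*Proof.* Put $c(s)=(s,-(\lambda s)^m)$ and let $r>1$. One *round* consists of two splittings:

* Split $c(s)$ horizontally into $(-\lambda s,-(\lambda s)^m)\in\Gamma$ and $(rs,-(\lambda s)^m)$.
* Split the latter point vertically into $(rs,(rs)^m)\in\Gamma$ and $c(rs)$.

The fraction of the mass that reaches $c(rs)$ is
$$\pi(r)=\frac{1+\lambda}{r+\lambda}\cdot\frac{r^m+\lambda^m}{r^m(1+\lambda^m)} .$$
We have $\pi(1)=1$ and, by (3),
$$-\pi'(1)=\frac1{1+\lambda}+\frac{m\lambda^m}{1+\lambda^m}=\frac{p(p-m)}{2p-m-1}+\frac{p(p-1)}{2p-m-1}=p. \tag{14}$$
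We can therefore fix $r>1$ such that $\pi=\pi(r)$ satisfies $\pi r^{q'}<1$.

If $z\in\Gamma$, take $\nu=\delta_z$. Otherwise, by the symmetry $z\mapsto-z$, assume $z=(a,\varphi(b))$ with $a>b$. Write $d=d(z)$, $\rho=\rho(z)$ and $s=2\rho/\min\{1,\lambda\}$.

Split $z$ horizontally into $(b,\varphi(b))\in\Gamma$ and $(s,\varphi(b))$. The second atom has mass $(a-b)/(s-b)\le d/\rho$. Split it vertically into $(s,s^m)\in\Gamma$ and $c(s)$. Then perform $J$ rounds.

The atoms created in round $j$ have total mass at most $(d/\rho)\pi^{j-1}$, and they satisfy $\rho(y-z)\le Cr^j\rho$. Hence
$$\int\rho(y-z)^q\,d\nu\le d^q+Cd\rho^{q-1}\Big(1+\sum_{j\ge1}\pi^{j-1}r^{jq}\Big)\le C(q,q')\,\Theta_q(z).$$
The only atom outside $\Gamma$ is $c(r^Js)$. Thus $\int\Theta_{q'}\,d\nu\le C\rho^{q'}(\pi r^{q'})^J$, which is at most $\varepsilon$ for large $J$. One value of $J$ works for all $z$ in a bounded set. ∎

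### 4.2. Realizing a laminate on every time slice

For $A\subset\mathbb R^{1+N}$, write $A_t=\{x:(t,x)\in A\}$. A *cell* is a bounded set defined by finitely many strict inequalities $at+b\cdot x<c$, each with $b\ne0$.

The boundary of a cell $P$ meets every time slice in a null set. Slightly decreasing the constants $c$ gives a cell $P'\Subset P$ for which $\sup_t|(P\setminus P')_t|$ is as small as we wish.

**Lemma 10.** *Let $\nu=\sum_i\nu_i\delta_{z_i}$ be a laminate with barycentre $z$, let $P$ be a cell, and let $\varepsilon>0$. There are $\phi\in C_c^\infty(P)$ and disjoint sets $P^i\subset P$, each a finite disjoint union of cells, such that:*

*(i) $|\phi|\le\varepsilon$, and $z+\mathcal D\phi$ stays within distance $\varepsilon$ of the convex hull of the $z_i$;*

*(ii) $|z+\mathcal D\phi-z_i|\le\varepsilon$ on $P^i$;*

*(iii) $\big||P^i_t|-\nu_i|P_t|\big|\le\varepsilon$ for every $t$.*

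*Proof.* Consider first a single splitting. Then $z_i=z+c_i\mathbf e$ for $i=1,2$, where $\mathbf e$ is $(1,0)$ or $(0,1)$ and $\nu_1c_1+\nu_2c_2=0$.

Let $\delta>0$. By mollifying a step function, we obtain a smooth 1-periodic function $f$ of mean zero with values between $c_1$ and $c_2$. It equals $c_i$ on an open interval $J_i\subset(0,1)$ with $\big||J_i|-\nu_i\big|\le\delta$. Let $f_1,f_2$ be periodic functions with $f_1'=f_2''=f$.

Choose a cell $P'\Subset P$ with $\sup_t|(P\setminus P')_t|\le\delta$, and choose $\chi\in C_c^\infty(P;[0,1])$ equal to $1$ on $P'$. For small $h>0$, set
$$\begin{aligned}&\phi=h^2\chi f_2(\theta),&&\theta=x_1/h,&&\text{if }\mathbf e=(1,0),\\&\phi=h^3\chi f_1(\theta),&&\theta=x_1/h+t/h^3,&&\text{if }\mathbf e=(0,1).\end{aligned}$$
In both cases $\phi=O(h^2)$ and $\mathcal D\phi=\chi f(\theta)\mathbf e+O(h)$, uniformly.

The sets $P^i=P'\cap\{\theta\in J_i+\mathbb Z\}$ are finite disjoint unions of cells. Each line parallel to the $x_1$-axis meets the convex set $P'_t$ in an interval. Hence $|P^i_t|=|J_i|\,|P'_t|+O(h)$, uniformly in $t$. Taking $\delta$ and then $h$ small proves the lemma for one splitting.

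In general, we use induction on the number of splittings. Realize the first splitting as above, with a small tolerance. In each of the finitely many resulting cells, realize the remaining splittings of the corresponding atom, with a much smaller tolerance. The sum of these functions has the required properties. ∎

### 4.3. The iteration

Let $\Omega\subset\mathbb R^{1+N}$ be bounded and open. For $g\ge0$, put
$$[g]=\sup_t\int_{\Omega_t}g(t,x)\,dx.$$
Call a continuous map $z:\Omega\to\mathbb R^2$ *admissible* if it takes values in $\Gamma$ outside a compact subset of $\Omega$. Adding $\mathcal D\phi$ with $\phi\in C_c^\infty(\Omega)$ preserves admissibility.

**Lemma 11.** *Let $z$ be admissible, let $m_*<q\le q'<p$, and let $\varepsilon>0$. There is $\phi\in C_c^\infty(\Omega)$ with*
$$|\phi|\le\varepsilon,\qquad[\Theta_{q'}(z+\mathcal D\phi)]\le\varepsilon,\qquad[\rho(\mathcal D\phi)^q]\le C(q,q')\,[\Theta_q(z)]+\varepsilon .$$

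*Proof.* Suppose $z\in\Gamma$ outside the compact set $K$, and let $K'\subset\Omega$ be a compact neighbourhood of $K$. Fix $\delta>0$. Apply Lemma 9 with tolerance $\delta$ to all the values of $z$ on $K'$. The resulting laminates are supported in one ball of $\mathbb R^2$, say of radius $L$ and centred at $0$.

Cover $K$ by the closures of finitely many disjoint cells $P\subset K'$, namely cubes of a fine grid in the coordinates $(t+x_1,x)$. Choose a value $z_P$ of $z$ on each cell, and let $\nu_P$ be its laminate. By uniform continuity, we can take the grid so fine that on each $P$,
$$|\Theta_q(z)-\Theta_q(z_P)|\le\delta,\qquad|\Theta_{q'}(z+y)-\Theta_{q'}(z_P+y)|\le\delta\quad\text{for }|y|\le2L+1 .$$

Let $n$ be the number of cells. Lemma 10, with a sufficiently small tolerance, gives $\phi_P\in C_c^\infty(P)$ such that $|\phi_P|\le\varepsilon$, $|\mathcal D\phi_P|\le2L+1$, and
$$\int_{P_t}\Psi(z_P+\mathcal D\phi_P)\,dx\le|P_t|\int\Psi\,d\nu_P+\frac\delta n\qquad\text{for every }t,$$
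both for $\Psi=\Theta_{q'}$ and for $\Psi=\rho(\cdot-z_P)^q$.

Let $\phi=\sum_P\phi_P$. On each time slice, $z+\mathcal D\phi=z\in\Gamma$ almost everywhere outside the cells. Summing over $P$ and using (13), we get
$$[\Theta_{q'}(z+\mathcal D\phi)]\le2\delta[1]+\delta,\qquad[\rho(\mathcal D\phi)^q]\le C(q,q')\big([\Theta_q(z)]+\delta[1]\big)+\delta .$$
Taking $\delta$ small finishes the proof. ∎

**Proof of Theorem 3.** Choose an open set $\Omega$ with $\operatorname{supp}\psi\subset\Omega\Subset\mathcal O$. The map $z_1=(\bar u,\varphi(\bar u))+\mathcal D\psi$ is admissible. Choose exponents $m_*<q_1<q_2<\cdots$ with $q_n\to p$, and put $C_n=C(q_n,q_{n+1})$.

Apply Lemma 11 repeatedly, with exponents $q_n,q_{n+1}$ and tolerance $2^{-n-1}\min\{\varepsilon,1/C_{n+1}\}$. This produces $\phi_n\in C_c^\infty(\Omega)$ and $z_{n+1}=z_n+\mathcal D\phi_n$ with $|\phi_n|\le2^{-n}\varepsilon$. For $n\ge2$ they satisfy
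$$[\Theta_{q_n}(z_n)]\le2^{-n}/C_n,\qquad[\rho(\mathcal D\phi_n)^{q_n}]\le2^{1-n}. \tag{15}$$
The function $\Phi=\psi+\sum_n\phi_n$ is continuous, is supported in $\overline\Omega$, and satisfies $\|\Phi-\psi\|_\infty\le\varepsilon$. By (15),
$$\sup_t\|\Delta\phi_n(t)\|_{L^{q_n}}\le2^{(1-n)/p},\qquad\sup_t\|\partial_t\phi_n(t)\|_{L^{q_n/m}}\le2^{(1-n)m/p}.$$
Since $\Omega$ is bounded, $\sum_n\mathcal D\phi_n$ converges uniformly in time with values in $L^q\times L^{q/m}$, for every $q\in[m_*,p)$. Its sum is therefore continuous in time with values in these spaces. In particular,
$$z_n\to z_\infty:=(\bar u,\varphi(\bar u))+\mathcal D\Phi\qquad\text{in }L^1(\Omega).$$
By (12) and (15), $d(z_n)\to0$ in measure. Hence $z_\infty\in\Gamma$ almost everywhere, which is the identity $\varphi(\bar u+\Delta\Phi)=\varphi(\bar u)+\partial_t\Phi$. Applying $\Delta$ to this identity shows that $\bar u+\Delta\Phi$ solves (1). ∎

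## 5. Proof of Theorem 1

For $u_0\in L^1\cap L^\infty$, there is a solution $\bar u\in C([0,T];L^1(\mathbb R^N))\cap L^\infty(S)$ with datum $u_0$ [BeC].

Let $q\ge p_m$. Every solution $u\in L^1\cap L^q(S)$ belongs to $L^{p_m}(S)$, and $\varphi(u)\in L^1(S)$ if $m>1$. If its datum is $u_0$, then $u=\bar u$ by Theorem 2(c).

Let $q<p_m$. By Theorem 2(b), $\bar u$ is continuous in $S$. Fix $\psi_0\in C_c^\infty(S)$ with $\|\psi_0\|_\infty=1$. Apply Theorem 3 with $\psi=k\psi_0$ and $\varepsilon=1/3$, for $k=1,2,\dots$, to obtain pairwise distinct functions $\Phi_k\in C_c(S)$.

The solutions $\bar u+\Delta\Phi_k$ have datum $u_0$ and belong to $C([0,T];L^1\cap L^q)$. They are pairwise distinct, because a compactly supported harmonic function vanishes. ∎
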